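\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbf U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}

\title{Regularity and Rigidity near Cylindrical Minimizing Cones for the One-Phase Free Boundary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the one-phase free boundary problem, $\eps$-regularity theorems are known near the flat solution and near cones with an isolated singularity. We prove one near cones that are singular along a subspace. It applies to cylinders $U\times\R^k$ over strictly stable, strictly minimizing, non-resonant cones, in particular to the cylinder over the De Silva--Jerison cone in every dimension $d\ge8$. The solutions are non-degenerate weak solutions and need not be minimizing. We show that such a cylindrical blow-up is unique, with a H\"older rate, and that the nearby points of top density lie on a $k$-dimensional $C^{1,\alpha}$ graph. Elsewhere along the axis the solution is modeled on a global solution asymptotic to the cylinder. We find the leading term at infinity of these global solutions and prove a Liouville theorem for solutions on one side of the cylinder. We also show that, up to translation and dilation, at most one classical solution in $\R^8$ is asymptotic to the De Silva--Jerison cylinder and increases along its axis.
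\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The one-phase free boundary problem asks for a function $u\geq0$ such that
\[
\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}.
\]
These are the Euler--Lagrange equations of the energy $\int|\nabla u|^2+\chi_{\{u>0\}}$. Alt and Caffarelli \cite{AC81} showed that the free boundary is smooth wherever $u$ is close to a half-plane solution $(X\cdot e)^+$. By the monotonicity formula of Weiss \cite{W98,W99}, every blow-up is one-homogeneous, so the remaining task is to describe solutions close to a singular cone. De Silva and Jerison \cite{DSJ09} found a singular minimizing cone in $\R^7$. There are none in dimensions up to four \cite{CJK04,JS15}, and the preprint \cite{OpenAI26} reports that there are none in dimensions five and six.

Much is known when the cone has an isolated singularity. Engelstein, Spolaor and Velichkov \cite{ESV20} proved that such a blow-up of a minimizer is unique. Engelstein, Restrepo and Zhao \cite{ERZ25} and Carducci and Velichkov \cite{CV26} removed the minimality assumption. The models for nearby smooth solutions come from the following result.

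\begin{theorem}[{\cite[Theorem 1.1]{DSJS22}}]\label{thm:DSJS}
Let $U$ be a minimizing cone in $\R^m$ whose only singular point is the origin. There are global minimizers $\underline U\le U\le\overline U$ whose free boundaries are analytic and have distance one from the origin. The positive parts of the graphs of $U$ and of the dilates of $\underline U$ and $\overline U$ foliate $\R^m\times(0,\infty)$.
\end{theorem}

For strongly integrable $U$, it is shown in \cite{ERZ25} that a global solution asymptotic to $U$ is a translate of $U$ or of one of these leaves. Jeong \cite[Theorem 1.5]{J26} deduced an $\eps$-regularity theorem: the free boundary of a non-degenerate weak solution close to $U$ is a small graph over that of $U$ or of a leaf, after a rigid motion.

Above the first singular dimension, cones with an isolated singularity account for at most countably many singular points of a minimizer. By dimension reduction, every singular point outside a set of lower dimension has a \emph{cylinder} $U\times\R^k$ among its blow-ups. The singular set is rectifiable \cite{EE19}, but none of the theorems above applies at these points. This is the next case of \cite[Questions 1.1 and 1.2]{J26}.

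\begin{question}\label{q}
Is a cylindrical blow-up unique? What is the structure of a weak solution which is close to a cylinder, or asymptotic to one at infinity?
\end{question}

\subsection{Main results}
Throughout, $U$ is as in Theorem \ref{thm:DSJS}, $k\ge1$ and $d=m+k$. We write $X=(x,y)\in\R^m\times\R^k$ and $r=|x|$, and set
\[
\U(x,y)=U(x),\qquad \Omega=\{\U>0\},\qquad S=\{x=0\},\qquad \Theta=|\Omega\cap B_1|.
\]
We call $S$ the spine. Rescalings are denoted by $u_{p,s}(X)=u(p+sX)/s$ and $u_s=u_{0,s}$. A \emph{solution} is a non-degenerate weak solution in the sense of Definition \ref{def:sol}. This is the class used in \cite{J26}, and it contains all minimizers.

A \emph{Jacobi field} of a classical solution $v$ is a function $\psi$, smooth up to the free boundary, with
\[
\Delta\psi=0\ \text{ in }\{v>0\},\qquad \partial_\nu\psi+H\psi=0\ \text{ on }\partial\{v>0\},
\]
where $\nu$ is the inner unit normal and $H=\operatorname{div}\nu$. Jacobi fields of $\U$ are only defined away from $S$. Let $\Lambda_1<\Lambda_2\le\cdots$ and $\phi_1>0,\phi_2,\dots$ be the eigenvalues and eigenfunctions of $-\Delta$ on the connected link $\Sigma=\{U>0\}\cap\mathbb S^{m-1}$ with this boundary condition. One has $-(m-2)^2/4\le\Lambda_1<0$; see \cite{JS15,DSJS22}. The functions $r^{\gamma_j}\phi_j(x/r)$ are Jacobi fields, where
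\[
\gamma_j=-\tfrac{m-2}{2}+\sqrt{\left(\tfrac{m-2}{2}\right)^2+\Lambda_j}.
\]
We put $\gamma=-\gamma_1>0$, $\bar\gamma=m-2-\gamma$ and $\Phi=r^{-\gamma}\phi_1$. Our hypotheses are the following.
\begin{enumerate}[label=(H\arabic*)]
\item $U$ is \emph{strictly stable and strictly minimizing}. That is, $\gamma<\frac{m-2}{2}$, and both $\overline U-U$ and $U-\underline U$ are asymptotic at infinity to positive multiples of $\Phi$.
\item $U$ is \emph{non-resonant}. That is, if $\gamma_j$ is an integer and $\gamma_j\le1$, then $r^{\gamma_j}\phi_j$ is generated by a translation or a rotation of $U$.
\end{enumerate}
By \cite[Theorem 1.1(iii)]{DSJS22}, when $\gamma<\frac{m-2}2$ a leaf can fail (H1) only by approaching $U$ at the faster rate $r^{-\bar\gamma}$. Following \cite{ERZ25}, we call $U$ \emph{strongly integrable} if $r^{\gamma_j}\phi_j$ is generated by a translation or a rotation whenever $j\geq2$ and $\gamma_j\le1$. Such a cone satisfies (H2) when $\gamma$ is not an integer. The De Silva--Jerison cone in $\R^7$ satisfies the hypotheses of all the theorems below (Lemma \ref{lem:DSJ}).

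\begin{theorem}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}. There is $\alpha\in(0,1)$ such that for every $\eps>0$ there is $\delta>0$ with the following property. Let $u$ be a solution in $B_3$ with $\|u-\U\|_{L^2(B_2)}<\delta$. For each $y\in B^k_{1/2}$ there are a point $p=p(y)=(x(y),y)$, a rotation $q=q(y)$ and a radius $\rho=\rho(y)\ge0$, with $|x(y)|+|q-\Id|+\rho\le\eps$, such that:
\begin{enumerate}
\item For $\rho<s\le\frac14$,
\begin{equation}\label{eq:main}
\sup_{B_1}|u_{p,s}\circ q-\U|\le\eps\left(s^\alpha+(\rho/s)^\alpha\right).
\end{equation}
Every singular point of $u$ in $B^m_{1/10}\times\{y\}$ has distance at most $\rho$ from $p$.
\item If $\rho>0$, then $\sup_{B_{1/\eps}}|u_{p,\rho}-v|\le\eps$ for some global solution $v$ which has blow-down $\U$ and is not a translate of $\U$.
\item The set $Z=\{p(y):\rho(y)=0\}$ consists exactly of the points of $B^m_{1/2}\times B^k_{1/2}$ with Weiss density at least $\Theta$. It is contained in the graph of a map $g:\R^k\to\R^m$ with $\|g\|_{C^{1,\alpha}}\le\eps$.
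\end{enumerate}
\end{theorem}

Away from a thin cone around the axis $p+qS$, estimate \eqref{eq:main} makes the free boundary a small $C^2$ graph over that of the rotated cylinder; see Lemma \ref{lem:lin}. If $Z$ meets every slice, then the singular set in $B^m_{1/10}\times B^k_{1/2}$ is a $C^{1,\alpha}$ submanifold of dimension $k$.

\begin{corollary}\label{cor:unique}
Assume {\rm(H1)} and {\rm(H2)}. If one blow-up of a solution $u$ at a point $p$ is $\U$, then $\sup_{B_1}|u_{p,s}-\U|=O(s^\alpha)$ as $s\to0$. In particular, the blow-up is unique.
\end{corollary}

The next two theorems concern the global solutions in Theorem \ref{thm:main}(2). Under (H1) we label the leaves as $V_\lambda$, $\lambda\in\R$, so that $V_0=U$ and $V_\lambda-U$ is asymptotic to $\lambda\Phi$. We regard them as functions on $\R^d$ which do not depend on $y$.

\begin{theorem}\label{thm:global}
Assume {\rm(H1)}, and let $u\not\equiv0$ be a global solution in $\R^d$.
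\begin{enumerate}
\item If $u\ge\U$ or $u\le\U$, then $u=V_\lambda$ for some $\lambda$.
\item Assume also {\rm(H2)}, and suppose that one blow-down of $u$ is $\U$. Then $u_R\to\U$ as $R\to\infty$. Unless $u=\U$, there is a nonzero Jacobi field $\psi$ of $\U$, homogeneous of some degree $\sigma\in[-\gamma,1)$, such that
\[
R^{-\sigma}(u-\U)(R\,\cdot)\to\psi\quad\text{locally uniformly in }\Omega .
\]
If $\sigma=-\gamma$, then $u$ is a leaf.
\end{enumerate}
\end{theorem}

Monotone solutions are the objects of the Bernstein problem for free boundaries \cite{EFY23}. They play the role of the entire minimal graph of Bombieri, De Giorgi and Giusti \cite{BDG69}.

\begin{theorem}\label{thm:graph}
Let $U$ be strongly integrable and satisfy {\rm(H1)}, with $\gamma>1$ not an integer. Let $G$ be a classical global solution in $\R^{m}\times\R$ which has blow-down $\U$, is nondecreasing in $y$, and is not independent of $y$. Then every global solution with these three properties, classical or not, equals $G$ up to a translation and a dilation. Moreover, for every $k\geq1$, a global solution in $\R^{m+k}$ with $\sigma=1-\gamma$ in Theorem \ref{thm:global} equals $G(x,y_1)$ up to an isometry and a dilation.
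\end{theorem}

For the De Silva--Jerison cone, the possible degrees after a translation are $-\gamma$, $1-\gamma$ and $2-\gamma$. They correspond to constant, linear and quadratic polynomials in $y$. We do not classify the solutions of the quadratic type, and Theorem \ref{thm:graph} makes no existence claim. Unlike \cite{J26}, we need strict minimality. We do not treat resonant cones.

To our knowledge, these results are new even for minimizers. For minimal hypersurfaces, Simon \cite{S93,S94} proved uniqueness of cylindrical tangent cones and the analogue of Theorem \ref{thm:main}(3) under hypotheses like (H1) and (H2). Sz\'ekelyhidi \cite{Sz20,Sz21} treated a resonant cylinder and developed non-concentration estimates in weighted supremum norms. Theorem \ref{thm:global}(1) is the counterpart of the Liouville theorem of Edelen and Sz\'ekelyhidi \cite{ESz24}, which extends \cite{S21}. The two-sided decay in \eqref{eq:main} is modeled on work of Edelen and Spolaor \cite{ES23}, and the choice of the center $p$ follows \cite{E24,J26}.

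\subsection{Outline of the proof}
Near the spine, $u$ is not a small perturbation of $\U$, and their difference might concentrate there. As in \cite{Sz21,ESz24}, we measure differences with a weight $r^{\beta}$, where $\beta$ lies between the two rates $\gamma$ and $\bar\gamma$. Those papers exclude concentration by constructing barriers. We instead rescale at a point of concentration, in the spirit of \cite{S97}. The limit is a Jacobi field of a leaf which is $O(r^{-\beta})$, or a solution which differs from a leaf by $O(r^{-\beta})$. The foliation rules out both, because its leaves separate at the slower rate $r^{-\gamma}$. This argument, in Section \ref{sec:nc}, uses no minimality of $u$. It also compares two different solutions, provided that one of them looks like a leaf at small scales.

In Section \ref{sec:near} we deduce a three-annulus inequality and prove Theorem \ref{thm:main}. In Section \ref{sec:global}, the distributional form of the equation gives an approximate conservation law, which identifies the leading term of the difference of two global solutions. We remove these terms by symmetries and finish by sliding.

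\subsection{AI Disclosure}
This paper was written by an AI system.

\section{Preliminaries}

\subsection{Non-degenerate weak solutions}

\begin{definition}\label{def:sol}
Fix $c_1,c_2,c_3>0$. A continuous function $u\ge0$ in $H^1_{\mathrm{loc}}(O)$, with $O\subseteq\R^d$ open, is a \emph{solution} if:
\begin{enumerate}
\item $u$ is harmonic in $\{u>0\}$, this set has locally finite perimeter, and $\Delta u$ is the surface measure of its reduced boundary;
\item whenever $p\in\partial\{u>0\}$ and $B_s(p)\Subset O$, the average of $u$ on $\partial B_s(p)$ lies in $[c_1s,c_2s]$, and $|\{u=0\}\cap B_s(p)|\ge c_3|B_s|$.
\end{enumerate}
It is \emph{classical} where its free boundary is smooth and $u$ is smooth up to it.
\end{definition}

After relaxing the constants, we may assume that all minimizers are solutions. Constants below may depend on $U$, $k$ and $c_1,c_2,c_3$. The Weiss energy is
\[
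W_u(p,s)=\int_{B_1}\left(|\nabla u_{p,s}|^2+\chi_{\{u_{p,s}>0\}}\right)-\int_{\partial B_1}u_{p,s}^2,
\]
and $W_u(p,0^+)$ is the density at $p$. We use the following known facts.
\begin{enumerate}[label=(P\arabic*)]
\item Solutions in $B_2$ whose free boundary meets $B_1$ satisfy uniform bounds and uniform Lipschitz bounds on compact subsets of $B_2$. We write $L$ for the Lipschitz constant in $B_1$ \cite{AC81}, \cite[Lemma 2.5]{J26}.
\item Suppose that solutions $u_i$ converge locally uniformly to $u\not\equiv0$ on a connected open set. Then $u$ is a solution. The convergence holds in $H^1_{\mathrm{loc}}$, the positivity sets converge in $L^1_{\mathrm{loc}}$, and the free boundaries converge locally in Hausdorff distance \cite[Lemmas 2.7 and 2.10]{J26}, \cite{KW25}. Consequently the Weiss energies converge, and on each compact subset of the interior of $\{u=0\}$ we have $u_i=0$ for large $i$.
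\item Where $u$ is classical, so are the $u_i$ for large $i$, and they converge smoothly together with their free boundaries \cite[Theorem 8.1]{AC81}, \cite{KN77}.
\item $W_u(p,s)$ is nondecreasing in $s$, and it is constant only when $u$ is one-homogeneous about $p$ \cite{W98}.
\end{enumerate}

Since $\U$ is not harmonic, solutions which converge to $\U$ in $L^1_{\mathrm{loc}}$ have free boundary points, and so they converge locally uniformly. The density of $\U$ is $\Theta>|B_1|/2$ on $S$ and at most $|B_1|/2$ elsewhere.

A global solution with nonempty free boundary is $L$-Lipschitz and satisfies
\begin{equation}\label{eq:nondeg}
\sup_{B_s(p)}u\ge cs\qquad\text{for all }p\in\overline{\{u>0\}},\ s>0.
\end{equation}
By Definition \ref{def:sol}(2), it suffices to check that $u(p)\ge c\dist(p,\partial\{u>0\})$ on $\{u>0\}$. Otherwise, after rescaling, solutions positive in $B_1$ would converge to a nonzero limit vanishing in $B_1$, contrary to (P2).

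\subsection{Comparison}

\begin{lemma}\label{lem:hom}
Let $v$ be a half-plane solution or $\U$. If $u\not\equiv0$ is a one-homogeneous global solution with $u\ge v$ or $u\le v$, then $u=v$.
\end{lemma}
\begin{proof}
By homogeneity, $\int\eta v\,\Delta u=\int\eta u\,\Delta v$ for every radial cutoff $\eta$. The ordering makes one side zero, so both are zero. In either case $u$ is harmonic in $\{v>0\}$ and vanishes on its boundary. The first Dirichlet eigenvalue of the link is simple, so $u=av$ in $\{v>0\}$. By the Faber--Krahn inequality, each component of the positivity set of a one-homogeneous solution occupies at least half of the sphere. As $\{u=0\}$ has positive measure, $\{u>0\}$ has no second component. Thus $u=av$, and Definition \ref{def:sol}(1) gives $a=1$.
\end{proof}

\begin{lemma}\label{lem:touch}
Let $u,v$ be global solutions with $u\ge v$ or $u\le v$, where $v$ is classical or $v=\U$. If $u(p)=v(p)$ at a point $p$ in the closure of $\{\min(u,v)>0\}$, then $u=v$ on a component of $\{v>0\}$.
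\end{lemma}
\begin{proof}
If $u(p)>0$, use the strong maximum principle. Otherwise $p$ lies on both free boundaries, and by Lemma \ref{lem:hom} the blow-ups of $u$ and $v$ at $p$ agree. If $v$ is classical near $p$, then so is $u$ by (P3), and the Hopf lemma applies.

It remains to consider $v=\U$ and $p=0$. The function $w=|u-\U|$ is superharmonic in $\Omega$. Test this with $\eta\U$, and test $\Delta\U\ge0$ with $\eta w$, where $\eta\geq0$ is a radial cutoff. We obtain $\int(\U\nabla w-w\nabla\U)\cdot\nabla\eta\ge0$. Hence $s^{-d-1}\int_{\partial B_s}w\U$ is nonincreasing in $s$. It tends to zero as $s\to0$, so $w=0$ in $\Omega$.
\end{proof}

\subsection{Linearization}

\begin{lemma}\label{lem:lin}
Let $v$ be a classical solution in an open set $O$, and let $u_i,v_i$ be solutions converging to $v$ locally uniformly in $O$.
\begin{enumerate}
\item On each compact set, for large $i$, the two free boundaries are normal graphs over $\partial\{v>0\}$. The $C^2$ distance of the graph functions is at most $C\sup|u_i-v_i|$, with the supremum taken over a slightly larger set.
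\item Suppose that $\eps_i\to0$ and that $w_i=(u_i-v_i)/\eps_i$ is locally uniformly bounded. Then a subsequence converges locally uniformly in $\{v>0\}$ to a Jacobi field $\psi$ of $v$. If $X_i\to X\in O$, then $\limsup|w_i(X_i)|\le|\psi(X)|$ when $X\in\overline{\{v>0\}}$, and $w_i(X_i)=0$ for large $i$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the usual linearization; see \cite[Section 5]{DSJS22} and \cite[Section 3]{ERZ25}. Only free boundary points need discussion. Near one, choose coordinates with $\nabla v\approx e_d$, and define the hodograph transform $h_u$ by $u(X',h_u(X',t))=t$ for $t\geq0$. It solves a fixed quasilinear elliptic equation with an oblique boundary condition. By (P3), $h_{v_i}-h_{u_i}$ solves a linear oblique problem whose coefficients converge smoothly, and it is bounded by $C\sup|u_i-v_i|$. Schauder estimates give (1). They also give $C^2$ subconvergence of $(h_{v_i}-h_{u_i})/\eps_i$ to a solution $f$ of the linearized problem. In the original variables, $\psi=f\,\partial_dv$ is a Jacobi field, and the mean value theorem in the direction $e_d$ gives the remaining claims.
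\end{proof}

Jacobi fields satisfy Schauder estimates up to the regular free boundary, and nonnegative ones satisfy the Harnack inequality there \cite[Theorem 5.2]{DSJS22}. The quotient of a Jacobi field by a positive one solves an elliptic equation with a Neumann condition and no zeroth order term. It therefore obeys the strong maximum principle up to the free boundary.

\subsection{The foliation}
From now on (H1) is in force. The leaves are continuous and nondecreasing in $\lambda$, and
\[
(V_\lambda)_s=V_{\lambda s^{-1-\gamma}}.
\]
Each set $\{V_\lambda>0\}$ is connected. Indeed, in $\R^m$ it has no bounded component, and far away it is diffeomorphic to the connected end of $\{U>0\}$. For $\lambda\neq0$ the free boundary has distance comparable to $|\lambda|^{1/(1+\gamma)}$ from $S$. Near $S$, the leaf is positive if $\lambda>0$ and zero if $\lambda<0$.

\begin{lemma}\label{lem:fol}
For $\lambda\ne0$, the Jacobi field $\Phi_\lambda=\partial_\lambda V_\lambda$ is comparable to $(r+|\lambda|^{1/(1+\gamma)})^{-\gamma}$ on $\overline{\{V_\lambda>0\}}$. As $\lambda\to0$, it converges to $\Phi$ locally uniformly in $\Omega$. In particular, for $\lambda>\mu$,
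\begin{align}
0\le V_\lambda-V_\mu&\le C(\lambda-\mu)r^{-\gamma}&&\text{everywhere},\label{eq:fol1}\\
V_\lambda-V_\mu&\ge c(\lambda-\mu)r^{-\gamma}&&\text{where }V_\mu>0\text{ and }r^{1+\gamma}\ge|\lambda|+|\mu|.\label{eq:fol2}
\end{align}
\end{lemma}
\begin{proof}
Scaling gives $(1+\gamma)\lambda\Phi_\lambda=V_\lambda-x\cdot\nabla V_\lambda$. By (H1), the harmonic functions $(V_\lambda-U)/\lambda$ converge to $\Phi$ locally in $\Omega$, together with their derivatives. Hence $\Phi_\lambda\to\Phi$. Since $\Phi_\lambda\ge0$, it is positive up to the free boundary. The Harnack inequality bounds it above and below on $\{r=1\}$, uniformly for small $\lambda$. The comparability follows by scaling, and the two inequalities by integration in $\lambda$.
\end{proof}

\begin{lemma}\label{lem:DSJ}
The De Silva--Jerison cone in $\R^7$ is strongly integrable, satisfies {\rm(H1)}, and has $1<\gamma<2$. In particular it satisfies {\rm(H2)}.
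\end{lemma}
\begin{proof}
Strong integrability is \cite[Theorem 2.9]{ERZ25}. Strict stability and the bound $\gamma<2$ are \cite[Theorem 1.1 and Proposition 1.4]{FTW26a}. Strict minimality comes from the barriers of \cite{DSJ09}, refined in \cite[Theorem 1.4]{FTW26b} and described in \cite[Section 1]{FTW26a}. These are a strict supersolution above $U$ and a strict subsolution below $U$. The dilates of each sweep out its side of $U$, and each approaches $U$ at a rate $r^{-b}$ with $\gamma<b<\bar\gamma$. A leaf with the rate $r^{-\bar\gamma}$ would lie between $U$ and any given dilate near infinity. By sliding it would do so everywhere, and hence equal $U$. Thus (H1) holds.

For the lower bound on $\gamma$, write $x=(z,x_m)$. The cone depends only on $|z|$ and $x_m$, and $z\neq0$ on $\overline\Sigma$. Let $f=\partial U/\partial|z|$. Since $fz_1/|z|=\partial_{z_1}U$ is a Jacobi field of degree zero, $f$ satisfies the Robin condition and $\Delta_\Sigma f=(m-2)|z|^{-2}f$. Its Rayleigh quotient is at most $-(m-2)$. So $\gamma(m-2-\gamma)=-\Lambda_1\ge m-2$, which forces $\gamma>1$.
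\end{proof}

\section{Non-concentration along the spine}\label{sec:nc}

Fix $\beta$ with $\gamma<\beta<\frac{m-2}{2}$, and define
\[
\|f\|_s=\sup_{B_s}r^\beta|f|.
\]
For Jacobi fields of $\U$ the supremum is taken over $\Omega\cap B_s$. This norm controls the $L^2(B_s)$ norm, and $\|u_s-v_s\|_1=s^{-1-\beta}\|u-v\|_s$. We begin with two Liouville theorems.

\begin{lemma}\label{lem:linL}
A Jacobi field $\psi$ of $V_\mu$ on $\R^d$ with $|\psi|\le Cr^{-\beta}$ vanishes.
\end{lemma}
\begin{proof}
Let $\Psi=\Phi_\mu$ if $\mu\neq0$, and let $\Psi=(r^{-\gamma}+r^{-\bar\gamma})\phi_1$ if $\mu=0$. This is a positive Jacobi field independent of $y$. The quotient $\psi/\Psi$ tends to zero uniformly as $r\to\infty$, and also as $r\to0$ when $\mu=0$. When $\mu>0$, the mean value property bounds $\psi$ uniformly near $S$. Suppose that $\sup\psi/\Psi>0$. After translating in $y$ and passing to a limit, we may assume that the supremum is attained. The quotient is then constant, contrary to its decay. The same argument applies to $-\psi$.
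\end{proof}

\begin{lemma}\label{lem:nonlinL}
A global solution $u$ with $|u-V_\mu|\le Kr^{-\beta}$ equals $V_\mu$.
\end{lemma}
\begin{proof}
We first show that, for each $\lambda\neq\mu$, the functions $u$ and $V_\lambda$ are ordered where $r$ is large. If $\lambda<\mu$, then \eqref{eq:fol2} gives $V_\lambda\le u$ there. Let $\lambda>\mu$, and let $u(X)>0$ with $r$ large. By \eqref{eq:nondeg}, there is a point $X'$ with $|X'-X|\le CKr^{-\beta}$ and $u(X')>K|x'|^{-\beta}$. Hence $V_\mu(X')>0$. By \eqref{eq:fol2} and the Lipschitz bound,
\[
(V_\lambda-u)(X)\ge c(\lambda-\mu)r^{-\gamma}-CKr^{-\beta}>0 .
\]

On each tube $\{r\le R\}$ the function $u$ is bounded. On the same tube, $V_\lambda\to\infty$ as $\lambda\to\infty$, and $V_\lambda=0$ when $\lambda$ is very negative. Thus $V_{-\lambda}\le u\le V_\lambda$ in $\R^d$ for large $\lambda$.

Let $\lambda_*=\inf\{\lambda\geq\mu:u\le V_\lambda\}$, and suppose that $\lambda_*>\mu$. There are $\lambda_i\uparrow\lambda_*$ and points $X_i$ with $u(X_i)>V_{\lambda_i}(X_i)$. By the first step, $|x_i|$ is bounded. Translating in $y$, we get a limit solution $u_\infty\le V_{\lambda_*}$ with equality at a point of $\overline{\{u_\infty>0\}}$. Lemma \ref{lem:touch} gives $u_\infty=V_{\lambda_*}$ on $\{V_{\lambda_*}>0\}$. But $|u_\infty-V_\mu|\le Kr^{-\beta}$, which contradicts \eqref{eq:fol2}. So $u\le V_\mu$. Sliding from below in the same way, with the contact point now in $\overline{\{V_{\lambda_*}>0\}}$, gives $u\ge V_\mu$.
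\end{proof}

Let $\cJ_s$ be the space of Jacobi fields of $\U$ in $B_s$ with $\|\psi\|_s<\infty$. The next proposition is our main tool. In the rest of the paper, the word leaf includes $V_0=\U$.

\begin{proposition}\label{prop:nc}
Let $u_i,v_i$ be solutions converging to $\U$ locally uniformly in $B_1$, and suppose that $\|u_i-v_i\|_1\le C\eps_i$ with $\eps_i\to0$. Assume:
\begin{enumerate}[label={\rm(A)}]
\item along any subsequence, if $\sup|y_i|<1$, $s_i\to0$ and $s_i\ge\eps_i^{1/(1+\beta)}+\dist((0,y_i),\partial\{v_i>0\})$, then a further subsequence of $(v_i)_{(0,y_i),s_i}$ converges to a leaf.
\end{enumerate}
Then a subsequence of $(u_i-v_i)/\eps_i$ converges locally uniformly in $\Omega\cap B_1$ to some $\psi\in\cJ_1$, and
\[
\eps_i^{-1}\|u_i-v_i\|_s\to\|\psi\|_s\qquad\text{for every }s<1.
\]
Condition {\rm(A)} holds whenever the $v_i$ are leaves.
\end{proposition}
\begin{proof}
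The last assertion follows from the scaling of the leaves. Lemma \ref{lem:lin} gives $\psi$, and it gives the convergence of the weighted suprema away from $S$. It remains to exclude a sequence $X_i=(x_i,y_i)\in B_s$ such that
\[
|x_i|\to0,\qquad |x_i|^\beta|u_i-v_i|(X_i)\ge\eta\eps_i
\]
for some $\eta>0$. Given such a sequence, put
\[
s_i=|x_i|+\eps_i^{1/(1+\beta)}+\dist((0,y_i),\partial\{v_i>0\})\to0,\qquad \tau_i=\eps_is_i^{-1-\beta}\le1.
\]
Let $\tilde u_i,\tilde v_i$ be the rescalings at $(0,y_i)$ by $s_i$, and let $\tilde X_i=(\tilde x_i,0)=(x_i/s_i,0)$. These functions are uniformly Lipschitz on balls which exhaust $\R^d$, and
\[
|\tilde u_i-\tilde v_i|\le C\tau_ir^{-\beta},\qquad |\tilde x_i|^\beta|\tilde u_i-\tilde v_i|(\tilde X_i)\ge\eta\tau_i .
\]
By (A) we may assume that $\tilde v_i\to V_\mu$. We may also assume that $\tau_i\to\tau$ and $\tilde X_i\to\tilde X$.

If $\tau>0$, a subsequence of $\tilde u_i$ converges to a global solution. This solution differs from $V_\mu$ at $\tilde X$ and is within $Cr^{-\beta}$ of $V_\mu$, contrary to Lemma \ref{lem:nonlinL}.

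If $\tau=0$, then $\tilde u_i\to V_\mu$. Set $w_i=(\tilde u_i-\tilde v_i)/\tau_i$. If $\mu=0$, the last two terms in $s_i$ are $o(s_i)$, so $\tilde X\notin S$. If $\mu\ne0$, then near each point of $S$ the functions $\tilde u_i,\tilde v_i$ are both positive or both zero for large $i$. So $w_i$ is harmonic there, and the mean value property bounds it uniformly. In both cases Lemma \ref{lem:lin} produces a Jacobi field of $V_\mu$ which is bounded by $Cr^{-\beta}$ and is nonzero at $\tilde X$. This contradicts Lemma \ref{lem:linL}.
\end{proof}

We now describe $\cJ_s$, following \cite{S21,ESz24}. Put $a_j=m-1+2\gamma_j>1$ and $L_j=\partial_r^2+a_jr^{-1}\partial_r+\Delta_y$. Let $\cH_\sigma$ be the span of the Jacobi fields
\begin{equation}\label{eq:basis}
r^{\gamma_j}\phi_j(x/r)P(r^2,y),
\end{equation}
where $P(r^2,y)$ is a polynomial which is homogeneous in $(r,y)$ of degree $\sigma-\gamma_j$ and satisfies $L_jP=0$. These spaces are finite-dimensional. The set $\cD=\{\sigma:\cH_\sigma\neq0\}$ is discrete, its least element is $-\gamma$, and $\cH_{-\gamma}=\R\Phi$.

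Under (H2), $\cH_1$ is spanned by the rotation fields of $U$ and the fields $y_l\,\partial_{x_i}U$. That is,
\begin{equation}\label{eq:H1}
\cH_1=\{AX\cdot\nabla\U:\ A\text{ skew-symmetric}\}.
\end{equation}

\begin{lemma}\label{lem:exp}
Every $\psi\in\cJ_1$ is a sum $\sum_{\sigma\in\cD}\psi_\sigma$ with $\psi_\sigma\in\cH_\sigma$, and the sum is orthogonal in $L^2(\Omega\cap\partial B_s)$ for each $s<1$. For $\tau\in\R$,
\begin{equation}\label{eq:exp}
\|\psi_\sigma\|_1\le C_\sigma\|\psi\|_1,\qquad \Big\|\sum_{\sigma\ge\tau}\psi_\sigma\Big\|_s\le C_\tau s^{\beta+\tau}\|\psi\|_1\quad\text{for }s\le\tfrac12 .
\end{equation}
\end{lemma}
\begin{proof}
The map $P\mapsto L_j((1-r^2-|y|^2)P)$ acts on the polynomials in $(r^2,y)$ of a given maximal degree. Integration by parts with the weight $r^{a_j}$ shows that it is injective, so it is bijective. Hence every polynomial in $(r^2,y)$ agrees on $\{r^2+|y|^2=1\}$ with one annihilated by $L_j$. By density of polynomials and completeness of the $\phi_j$, the fields \eqref{eq:basis} span a dense subspace of $L^2(\Omega\cap\partial B_1)$.

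Let $Y\in\cH_\sigma$ and $c(s)=\int_{\Omega\cap\partial B_1}\psi(s\,\cdot)Y$. Schauder estimates give $|\nabla\psi|\lesssim r^{-\beta-1}$ locally in $B_1$. So in Green's formula the boundary terms on $\{r=t\}$ are $O(t^{m-2-\beta-\gamma})$, and they vanish as $t\to0$. It follows that $c(s)$ is a combination of $s^\sigma$ and $s^{2-d-\sigma}$. The second power is excluded because $|c(s)|\le Cs^{-\beta}$ and $2-d-\sigma<-\beta$. Applied to $\psi\in\cH_{\sigma'}$, this proves the orthogonality. For general $\psi$ it proves the expansion, and the first bound in \eqref{eq:exp} follows.

The second bound follows by orthogonality and scaling from
\[
M:=\sup_{\Omega\cap B_1}(1-|X|)^{d/2}r^\beta|\psi|\le C\|\psi\|_{L^2(\Omega\cap B_1)}\qquad(\psi\in\cJ_1).
\]
If this inequality fails, there are $\psi_i$ with $M=1$ and $\|\psi_i\|_{L^2}\to0$. Choose $X_i$ where the weighted value is at least $\frac12$. Local estimates away from $S$ force $|x_i|/(1-|X_i|)\to0$. The functions $(1-|X_i|)^{d/2}|x_i|^\beta\psi_i((0,y_i)+|x_i|\,\cdot)$ then subconverge to a nonzero Jacobi field on $\R^d$ bounded by $r^{-\beta}$. This contradicts Lemma \ref{lem:linL}.
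\end{proof}

\section{Non-degenerate weak solutions near a cylindrical cone}\label{sec:near}

In this section we assume (H1) and (H2). For a solution $u$ in $B_2$, define the excess
\[
E(u)=\min_{q\in SO(d)}\|u\circ q-\U\|_1 .
\]
If $E(u)$ is small, then the free boundary meets $B_1$, and $u$ is $L$-Lipschitz there. Let $\mathcal G$ be the group of rigid motions which preserve $\U$. Its elements preserve $S$.

\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item For $Q$ in a compact set of rigid motions, $\dist(Q,\mathcal G)\le C\|\U\circ Q-\U\|_{L^1(B_1)}$. The same holds for rotations $Q$, with $\mathcal G\cap SO(d)$ in place of $\mathcal G$.
\item If $u$ is $L$-Lipschitz in $B_1$, $\|u-\U\|_1\le1$ and $q\in SO(d)$, then
\[
\sup_{B_1}|u-\U|\le C\|u-\U\|_1^{1/(1+\beta)},\qquad\|u\circ q-\U\|_1\le C\left(\|u-\U\|_1+|q-\Id|\right).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By unique continuation, the right side vanishes only on $\mathcal G$. At the identity, the differential of $Q\mapsto\U\circ Q$ sends a Killing field $\zeta$ to $\zeta\cdot\nabla\U$. Its kernel is the Lie algebra of $\mathcal G$. The estimate follows near $\mathcal G$, and elsewhere by compactness. The argument for rotations is the same.

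(2) The first bound follows by comparing with a nearby point at which $r\ge c\|u-\U\|_1^{1/(1+\beta)}$. For the second, let $e=\|u-\U\|_1+|q-\Id|$, and assume $e\le1$. Where $r\ge2e$, the weights at $X$ and $qX$ are comparable, and the bound follows from the triangle inequality. Where $r\le2e$, the first bound gives $r^\beta|u\circ q-\U|\le Ce^{\beta+1/(1+\beta)}\le Ce$.
\end{proof}

Fix $\alpha_0\in(0,1)$ such that $2\alpha_0\le|\sigma-1|$ for all $\sigma\in\cD\setminus\{1\}$.

\begin{lemma}\label{lem:3ann}
There are $\theta\in(0,\frac14)$ and $\delta_0>0$ such that for every solution $u$ in $B_2$ with $E(u)\le\delta_0$,
\[
E(u_\theta)\ge\theta^{\alpha_0}E(u)\quad\Longrightarrow\quad E(u_{\theta^2})\ge\theta^{-\alpha_0}E(u_\theta).
\]
\end{lemma}
\begin{proof}
We choose $\theta$ below, in terms of the constants in Lemma \ref{lem:exp}. Suppose that $u_i$ are counterexamples with $\eps_i=E(u_i)\to0$. Then $\eps_i>0$, and after rotating, $\|u_i-\U\|_1=\eps_i$. By Proposition \ref{prop:nc} we may assume that $(u_i-\U)/\eps_i\to\psi$, with $\|\psi\|_1\le1$. Split $\psi=\psi_-+\psi_1+\psi_+$ into the parts of degree less than, equal to, and greater than one. Write $n(f,s)=s^{-1-\beta}\|f\|_s$.

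By \eqref{eq:H1}, $\psi_1=AX\cdot\nabla\U$. For $q_i=\exp(-\eps_iA)$ we have $(u_i\circ q_i-\U)/\eps_i\to\psi_-+\psi_+$. Lemma \ref{lem:rigid}(2) allows us to apply Proposition \ref{prop:nc} to $u_i\circ q_i$. With \eqref{eq:exp}, this gives
\[
\theta^{\alpha_0}\le\limsup\eps_i^{-1}E((u_i)_\theta)\le n(\psi_-,\theta)+C\theta^{2\alpha_0}.
\]
If $C\theta^{\alpha_0}\le\frac12$, then $\psi_-\neq0$ and the right side is at most $2n(\psi_-,\theta)$.

Now let $q_i'$ be optimal for $(u_i)_{\theta^2}$, whose excess is $O(\eps_i)$. By Lemma \ref{lem:rigid}(1), after multiplying on the right by an element of $\mathcal G$, we have $|q_i'-\Id|=O(\eps_i)$. So along a subsequence, $(u_i\circ q'_i-\U)/\eps_i\to\psi+\psi_1'$ for some $\psi_1'\in\cH_1$. The field $\psi_-$ lies in a fixed finite-dimensional space, on which all norms are equivalent. By orthogonality,
\[
\liminf\eps_i^{-1}E((u_i)_{\theta^2})\ge n(\psi+\psi_1',\theta^2)\ge c\,n(\psi_-,\theta^2)\ge c'\theta^{-2\alpha_0}n(\psi_-,\theta).
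\]
The constants do not depend on $\theta$. Choosing $\theta$ with $c'\theta^{-\alpha_0}>2$ gives a contradiction.
\end{proof}

\begin{proposition}\label{prop:neck}
For every $\delta_1\in(0,\delta_0]$ and all sufficiently small $\eta>0$ the following holds. Let $u$ be a solution in $B_2$ and let $\rho\in[0,1)$. Suppose that
\[
e:=\|u-\U\|_1\le\delta_1/4,\qquad W_u(0,1)-W_u(0,\eta\rho)\le\eta .
\]
Then there is $q\in SO(d)$ with $|q-\Id|\le Ce$ and
\[
\|u_s\circ q-\U\|_1\le C\left(es^{\alpha_0}+\delta_1(\rho/s)^{\alpha_0}\right)\qquad\text{for }\rho<s\le1 .
\]
The constant $C$ does not depend on $\delta_1$ or $\eta$.
\end{proposition}
\begin{proof}
Let $\tau=(1-\theta^{\alpha_0})\delta_1/4$. If $\eta$ is small, every solution $v$ in $B_2$ with $E(v)\le\delta_0$ and $W_v(0,1)-W_v(0,\eta)\le\eta$ satisfies $|E(v_\theta)-E(v)|\le\tau$. Indeed, by (P4) a limit of counterexamples would be one-homogeneous in $B_1$, and $E$ is continuous under uniform convergence.

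Put $E_j=E(u_{\theta^j})$. Let $N$ be the largest integer with $\theta^N\ge\rho$, and let $N=\infty$ if $\rho=0$. We claim that $E_j\le\delta_1$ for $j\le N$. If $j$ is the first index for which this fails, then $E_{j-1}\ge E_j-\tau>E_0$. So $E_{l+1}>E_l$ for some $l\le j-2$. Repeated use of Lemma \ref{lem:3ann} gives $E_j\ge\theta^{-\alpha_0}E_{j-1}$. Hence $E_j-E_{j-1}>(1-\theta^{\alpha_0})\delta_1>\tau$, a contradiction.

Let $j_*$ be the first $j<N$ with $E_{j+1}>\theta^{\alpha_0}E_j$, and let $j_*=N$ if there is none. Then
\[
E_j\le\theta^{j\alpha_0}e\quad\text{for }j\le j_*.
\]
After $j_*+1$ the sequence grows geometrically, by Lemma \ref{lem:3ann}. So if $j_*<N$, then $N$ is finite and
\[
E_j\le C\theta^{(N-j)\alpha_0}\delta_1\quad\text{for }j_*\le j\le N .
\]

By Lemma \ref{lem:rigid}(1), we can choose optimal rotations $q_j$ at the scales $\theta^j$ with $|q_0-\Id|\le Ce$ and $|q_{j+1}-q_j|\le C(E_j+E_{j+1})$. Let $q=q_{j_*}$, or $q=\lim q_j$ if $j_*=\infty$. Summing geometric series gives $|q-\Id|\le Ce$ and
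\[
E_j+|q_j-q|\le C\left(e\theta^{j\alpha_0}+\delta_1(\rho/\theta^j)^{\alpha_0}\right).
\]
Lemma \ref{lem:rigid}(2) gives the estimate for $s=\theta^j$. The other values of $s$ follow by restriction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\eps$ is small. Take $\delta_1$ small in terms of $\eps$, and take $\eta<\Theta-|B_1|/2$ as in Proposition \ref{prop:neck}. Below, $o(1)$ refers to $\delta\to0$ and is uniform in $y$. For $p\in\overline{B}{}^m_{1/2}\times B^k_{1/2}$, let
\[
\varrho(p)=\inf\left(\{s\in(0,1]:W_u(p,s)\ge\Theta-\eta/2\}\cup\{1\}\right).
\]
This function is lower semicontinuous. Let $p=p(y)$ be any point at which it is least on the slice $\overline{B}{}^m_{1/2}\times\{y\}$, and put $\rho=\varrho(p)/\eta$.

For each fixed $s$ we have $W_u((0,y),s)=\Theta+o(1)$. Hence $\rho=o(1)$. At any limit point of $p$ as $\delta\to0$, the density of $\U$ is at least $\Theta-\eta/2$, so that point lies on $S$. Therefore
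\[
x(y)=o(1),\qquad \|u_{p,1/4}-\U\|_1=o(1),\qquad W_u(p,\tfrac14)\le\Theta+\eta/2 .
\]
Proposition \ref{prop:neck}, applied to $u_{p,1/4}$, gives $q=\Id+o(1)$ with
\begin{equation}\label{eq:weighted}
\|u_{p,s}\circ q-\U\|_1\le o(1)s^{\alpha_0}+C\delta_1(\rho/s)^{\alpha_0}\qquad\text{for }\rho<s\le\tfrac14 .
\end{equation}
By Lemma \ref{lem:rigid}(2), this proves \eqref{eq:main} with $\alpha=\alpha_0/(1+\beta)$, and with an arbitrarily small multiple of $\eps$ in place of $\eps$. Let $X\in B^m_{1/10}\times\{y\}$ satisfy $|X-p|>\rho$, and take $s=2|X-p|$. After rescaling, $X$ has distance at least $\frac14$ from $qS$. By (P3), it is not singular. This proves (1).

Suppose that (2) fails along a sequence $\delta\to0$. A subsequence of $u_{p,\rho}$ converges locally uniformly to a global solution $v$. By \eqref{eq:weighted}, $\|v_s-\U\|_1\le Cs^{-\alpha_0}$ for $s>1$, so $v$ has blow-down $\U$. The minimality of $\varrho(p)$ gives $W_v((x,0),\eta)\le\Theta-\eta/2$ for every $x\in\R^m$. A translate of $\U$ has Weiss energy $\Theta$ at all scales at one such point. So $v$ is not a translate of $\U$, which is a contradiction.

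We turn to (3). If $\rho(y)=0$, then \eqref{eq:main} shows that the density at $p(y)$ is $\Theta$. Conversely, a point of density at least $\Theta$ has $\varrho=0$. It is a minimum point on its slice, so the estimates above hold there with $\rho=0$.

Let $p=(x,y)$ and $p'=(x',y')$ be two such points, and let $s=|p-p'|$. Write the planes $qS$ and $q'S$ as graphs of linear maps $A,A':\R^k\to\R^m$. If $s\le\frac18$, apply \eqref{eq:main} at both points at the scale $2s$. The two corresponding cylinders differ by at most $C\eps s^{1+\alpha}$ on $B_s(p)$. By Lemma \ref{lem:rigid}(1), their spines are close:
\[
|A-A'|\le C\eps s^\alpha,\qquad |x'-x-A(y'-y)|\le C\eps s^{1+\alpha}.
\]
For $s\ge\frac18$ these inequalities hold because $x,x',A,A'$ are $o(1)$. They imply $s\le2|y-y'|$, so each slice contains at most one such point. Whitney's extension theorem now provides $g$. Since $\eps$ may be replaced by a small multiple in these estimates, (3) follows.
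\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
For a suitable small $s$, Theorem \ref{thm:main} applies to $u_{p,s}$, and the origin has density $\Theta$. So \eqref{eq:main} holds at the origin with $\rho=0$. The limiting cylinder must be the given blow-up $\U$.
\end{proof}

\section{Global solutions asymptotic to a cylindrical cone}\label{sec:global}

\subsection{The leading term of a difference}
For $Y\in\cH_\sigma$, the function $Y^*=|X|^{2-d-2\sigma}Y$ is again a Jacobi field of $\U$. The next lemma is a Green's formula with a small error.

\begin{lemma}\label{lem:flux}
There is $\kappa_0>0$ with the following property. Let $u,v$ be global solutions for which $e=\|u-\U\|_8+\|v-\U\|_8$ is small. Let $Y\in\cH_\sigma$, and let $\chi$ be smooth, radial and supported in $\{1\le|X|\le4\}$. Then
\[
\Big|\int_\Omega(u-v)\,\Delta(\chi Y^*)\Big|\le Ce^{\kappa_0}\|u-v\|_8,
\]
where $C$ depends on $Y$ and on bounds for finitely many derivatives of $\chi$.
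\end{lemma}
\begin{proof}
Put $\eps=\|u-v\|_8$. For small $t>0$, let $f=\zeta(r/t)\chi Y^*$, where the cutoff $\zeta$ is zero on $[0,1]$ and one on $[2,\infty)$. Both cutoffs have zero normal derivative on $\partial\Omega$, so $\partial_\nu f+Hf=0$ there. The difference $\Delta f-\Delta(\chi Y^*)$ is supported in $\{r\le2t\}$ and bounded by $Ct^{-2}r^{-\gamma}$. Replacing $\chi Y^*$ by $f$ therefore changes the integral by at most $C\eps t^{m-2-\beta-\gamma}$.

Below, $N$ denotes a constant which may increase from line to line and depends only on $m$ and $\beta$. Extend $f$ to a smooth function supported in $B_5\cap\{r\ge t/2\}$, with $C^2$ norm at most $Ct^{-N}$. Suppose that $et^{-N}$ is small. Apply Lemma \ref{lem:lin}(1) in balls of radius comparable to their distance from $S$. On the support of $f$, both free boundaries are graphs over $\partial\Omega$ with $C^2$ norm at most $Cet^{-N}$, and the graph functions differ by at most $C\eps t^{-N}$. By Definition \ref{def:sol}(1),
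\[
\int_{\R^d}(u-v)\Delta f=\int_{\partial\{u>0\}}f-\int_{\partial\{v>0\}}f .
\]
On the left, the part of the integral outside $\Omega$ comes from a strip of width $Cet^{-N}$, so it is $O(e\eps t^{-N})$. On the right, interpolate linearly between the two graphs. The derivative of $\int f$ along this family is the integral of $\partial_\nu f+Hf$ times the normal velocity. The first factor is $O(et^{-N})$, since it vanishes on $\partial\Omega$, and the second is $O(\eps t^{-N})$. The total error is thus at most $C\eps(t^{m-2-\beta-\gamma}+et^{-N})$. Take $t=e^{1/(2N)}$.
\end{proof}

Call a global solution $v$ \emph{tame} if, whenever $s_i\to\infty$ and $s_i\ge\dist((0,y_i),\partial\{v>0\})$, a subsequence of $v_{(0,y_i),s_i}$ converges to a leaf. Leaves are tame. If $v$ is tame, then $v_i=v_{R_i}$ satisfies (A) whenever $\eps_iR_i^{1+\beta}\to\infty$.

\begin{proposition}\label{prop:lead}
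Let $u,v$ be global solutions with $u_R,v_R\to\U$ as $R\to\infty$, and let $v$ be tame. Put $w=u-v$ and $D(R)=\|w\|_R$. Suppose that $D$ is unbounded, and define $\sigma$ by $\beta+\sigma=\limsup_{R\to\infty}\log D(R)/\log R$.
\begin{enumerate}
\item We have $\sigma\in\cD$, and along some sequence $R\to\infty$ the functions $R^\beta w(R\,\cdot)/D(R)$ converge to a nonzero element of $\cH_\sigma$.
\item If $\|u_R-\U\|_1+\|v_R-\U\|_1=O(R^{-a})$ for some $a>0$, then $\sigma<1$ and $D(R)=O(R^{\beta+\sigma})$. Moreover, $R^{-\sigma}w(R\,\cdot)$ converges locally uniformly in $\Omega$, as $R\to\infty$, to a nonzero element of $\cH_\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $D$ is nondecreasing, $D(R)\to\infty$, and $D(R)=o(R^{1+\beta})$. Fix $\eps>0$ so small that $[\sigma-\eps,\sigma+\eps]$ contains no point of $\cD$ except possibly $\sigma$. Let $\tau\in\{\sigma-\eps,\sigma\}$ be such that $R^{-\beta-\tau}D(R)$ is unbounded on $[1,\infty)$. This always holds for $\tau=\sigma-\eps$. Choose $R_i\ge1$ to maximize
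\[
\frac{D(R)}{R^{\beta+\tau}+i^{-1}R^{\beta+\sigma+\eps}} .
\]
The maximal values tend to infinity. Hence $R_i\to\infty$, and
\begin{equation}\label{eq:pick}
R_i^{-\beta-\tau}D(R_i)\to\infty,\qquad D(sR_i)\le\max(s^{\beta+\tau},s^{\beta+\sigma+\eps})D(R_i)\quad\text{for }s\ge1/R_i .
\end{equation}
Apply Proposition \ref{prop:nc} to $u_{R_i}$ and $v_{R_i}$ on larger and larger balls, with $\eps_i=R_i^{-1-\beta}D(R_i)$. A subsequence of $R_i^\beta w(R_i\,\cdot)/D(R_i)$ converges to a Jacobi field $\psi$ with $\|\psi\|_1=1$ and $\|\psi\|_s\le\max(s^{\beta+\tau},s^{\beta+\sigma+\eps})$ for all $s>0$. By the first bound in \eqref{eq:exp}, applied at every scale, only degrees in $[\tau,\sigma+\eps]$ occur in $\psi$. This proves (1).

In (2), the rate gives $\sigma\le1-a$. Let $\chi_0$ be a smooth function which is zero on $[0,1]$ and one on $[2,\infty)$. Define $b(R)\in\cH_\sigma$ by
\[
\langle b(R),Y\rangle_{L^2(\Omega\cap\partial B_1)}=\frac{1}{2-d-2\sigma}\int_\Omega w\,\Delta\big(\chi_0(|X|/R)Y^*\big)\qquad(Y\in\cH_\sigma).
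\]
A computation in polar coordinates shows that this formula returns $w$ itself when $w\in\cH_\sigma$. Hence, by scaling and dominated convergence, along the sequences above
\begin{equation}\label{eq:b}
b(R_i)=R_i^{-\beta-\sigma}D(R_i)\,(\psi+o(1)).
\end{equation}
Put $\kappa=a\kappa_0$. For $R\le R'\le2R$, Lemma \ref{lem:flux} gives
\[
|b(R')-b(R)|\le CR^{-\kappa}R^{-\beta-\sigma}D(8R)\le CR^{-\kappa/2}.
\]
So $b(R)=b_\infty+O(R^{-\kappa/2})$ for some $b_\infty\in\cH_\sigma$.

Take $\eps<\kappa/2$ and $\tau=\sigma-\eps$. Then \eqref{eq:pick} and \eqref{eq:b} give $|b(R_i)|\ge R_i^{-\eps}$ for large $i$, so $b_\infty\ne0$. If $R^{-\beta-\sigma}D(R)$ were unbounded, the choice $\tau=\sigma$ would give $|b(R_i)|\to\infty$, which is impossible. Thus $D(R)=O(R^{\beta+\sigma})$. By Lemma \ref{lem:lin}, the family $R^{-\sigma}w(R\,\cdot)$ is precompact. Every limit satisfies $\|\cdot\|_s\le Cs^{\beta+\sigma}$ for all $s>0$, so it lies in $\cH_\sigma$ and equals $b_\infty$.
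\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
In case (2), choose $R_j\to\infty$ with $u_{R_j}\to\U$. Then $W_u(0,R)\uparrow\Theta$. For a fixed large $R_0$, Proposition \ref{prop:neck} applies to $u_{R_j}$ with $\rho=R_0/R_j$. Letting $j\to\infty$ gives
\begin{equation}\label{eq:rate}
\|u_R-\U\|_1=O(R^{-\alpha_0}).
\end{equation}
If $\|u-\U\|_R$ is bounded, then $u=\U$ by Lemma \ref{lem:nonlinL}. Otherwise Proposition \ref{prop:lead}(2), with $v=\U$, gives $\sigma$ and $\psi$.

Suppose that $\sigma=-\gamma$, so that $\psi=\lambda\Phi$. Then $R^\gamma(u-V_\lambda)(R\,\cdot)\to0$ in $\Omega$. Since $\min\cD=-\gamma$, Proposition \ref{prop:lead}(2) with $v=V_\lambda$ shows that $\|u-V_\lambda\|_R$ is bounded. Lemma \ref{lem:nonlinL} gives $u=V_\lambda$.

In case (1), $u$ has a nonempty free boundary. Its blow-downs are nonzero and one-homogeneous, so they equal $\U$ by Lemma \ref{lem:hom}. If $u\ne\U$, then Lemma \ref{lem:nonlinL} and Proposition \ref{prop:lead}(1) give a nonzero element of $\cH_\sigma$ which does not change sign. It is not orthogonal to $\Phi$, so $\sigma=-\gamma$. By the definition of $\sigma$, $\|u_R-\U\|_1=O(R^{-\gamma})$. Thus Proposition \ref{prop:lead}(2) applies, and the preceding paragraph shows that $u$ is a leaf.
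\end{proof}

\subsection{Monotone solutions}
We need two more lemmas. The first shows that a solution which is relatively close to a smooth leaf stays close to a leaf down to the scale of its core.

\begin{lemma}\label{lem:leaf}
There are $\delta_2,\kappa>0$ with the following property. Let $u$ be a solution in $B_2$ with $\|u-V_\lambda\|_1\le\delta_2|\lambda|$, where $0<|\lambda|\le\delta_2$. Then there is $\lambda_*$ with $|\lambda_*-\lambda|\le|\lambda|/2$ and
\[
\|u-V_{\lambda_*}\|_s\le C|\lambda|s^{\beta-\gamma+\kappa}\qquad\text{for }|\lambda|^{1/(1+\gamma)}\le s\le1 .
\]
\end{lemma}
\begin{proof}
Let $2\kappa$ be the gap between $-\gamma$ and the next element of $\cD$. We claim that there are $\vartheta\in(0,\frac12)$ and $\delta>0$ such that, if $|\lambda|\le\delta$ and $e=\|u-V_\lambda\|_1\le\delta$, then some $\lambda'$ satisfies
\[
|\lambda'-\lambda|\le Ce,\qquad\|u-V_{\lambda'}\|_\vartheta\le\vartheta^{\beta-\gamma+\kappa}e .
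\]
Indeed, consider counterexamples with $\lambda_i,e_i\to0$. By Proposition \ref{prop:nc} and Lemma \ref{lem:exp}, we may assume that $(u_i-V_{\lambda_i})/e_i\to a\Phi+\psi'$, where $|a|\le C$ and $\|\psi'\|_\vartheta\le C\vartheta^{\beta-\gamma+2\kappa}$. Put $\lambda_i'=\lambda_i+ae_i$. By Lemma \ref{lem:fol} and Proposition \ref{prop:nc}, $e_i^{-1}\|u_i-V_{\lambda_i'}\|_\vartheta\to\|\psi'\|_\vartheta$. This is a contradiction if $C\vartheta^\kappa<1$.

Apply the claim successively at the scales $s_j=\vartheta^j$, as long as $s_j^{1+\gamma}\ge2|\lambda|/\delta$. We obtain parameters $\lambda_j$, with $\lambda_0=\lambda$, such that
\[
\|u-V_{\lambda_j}\|_{s_j}\le\delta_2|\lambda|s_j^{\beta-\gamma+\kappa},\qquad|\lambda_{j+1}-\lambda_j|\le C\delta_2|\lambda|s_j^\kappa .
\]
For small $\delta_2$ these bounds keep $|\lambda_j-\lambda|\le|\lambda|/2$, and they verify the hypotheses of the claim at each step. Let $\lambda_*$ be the last parameter, and use \eqref{eq:fol1}.
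\end{proof}

Fix a point $x_0\in\Sigma$.

\begin{lemma}\label{lem:pos}
Let $k=1$. A positive Jacobi field $\psi$ of $\U$ on $\R^d$ satisfies $\psi(sx_0,0)\ge cs^{-\gamma}\psi(x_0,0)$ for $0<s<\frac12$.
\end{lemma}
\begin{proof}
Normalize $\psi(x_0,0)=1$. The Jacobi field $Y=\big(\frac12-y^2+\frac{r^2}{m-2\gamma}\big)\Phi$ is negative on $\{|y|=1,\ r\le\frac12\}$. By the Harnack inequality, $cY\le\psi$ on $\{r=\frac12,\ |y|\le1\}$. For $\eps>0$, the field $cY-\eps r^{-\bar\gamma}\phi_1$ is negative near $S$. The maximum principle shows that it lies below $\psi$ on $\{r\le\frac12,\ |y|\le1\}$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
The hypotheses imply (H2). They also imply that the only elements of $\cD$ which are at most $1-\gamma$ are $-\gamma$ and $1-\gamma$, and that $\cH_{1-\gamma}$ is spanned by the fields $y_l\Phi$. In Steps 1--3 we take $k=1$.

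\smallskip
\emph{Step 1: the leading term.} Let $u$ be a global solution with the three stated properties, and let $\psi\in\cH_\sigma$ be given by Theorem \ref{thm:global}. If $\sigma=0$, then $\psi=p\cdot\nabla\U$ for some $p$. In this case $(u(\cdot-p)-\U)(R\,\cdot)\to0$, so $u(\cdot-p)$ has negative degree. We may therefore assume that $\sigma\ne0$. Also $\sigma\ne-\gamma$, because $u$ is not a leaf.

By strong integrability, $\psi$ then depends on $y$. The field $\partial_y\psi\in\cH_{\sigma-1}$ is nonnegative and nonzero, so it is not orthogonal to $\Phi$. Hence $\sigma=1-\gamma$ and $\psi=by\Phi$ with $b>0$. After a dilation, $b=1$. We normalize $G$ in this way. It remains to prove that a global solution $u$ in $\R^{m+k}$ with leading term $y_1\Phi$ equals $G(x,y_1+h)$ for some $h$.

\smallskip
\emph{Step 2: $G$ is tame.} By Proposition \ref{prop:lead}(2), Lemma \ref{lem:fol} and Proposition \ref{prop:nc}, the functions $R^\gamma(G_R-V_{\pm R^{-\gamma}})$ converge to $(y\mp1)\Phi$. Their weighted suprema on $B_t((0,\pm1))$ converge too, and the limits are at most $Ct^{1+\beta-\gamma}$. Thus, for fixed $t\in(0,\frac12)$ and large $|y|$,
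\[
\|G_{(0,y),t|y|}-V_\lambda\|_1\le Ct|\lambda|,\qquad\text{where }\lambda=y(t|y|)^{-1-\gamma}.
\]
Fix $t$ with $Ct\le\delta_2$, and put $\rho(y)=|y|^{1/(1+\gamma)}$. For large $|y|$, Lemma \ref{lem:leaf} gives $\lambda(y)$ with $\frac12\le\lambda(y)/y\le\frac32$ and
\begin{equation}\label{eq:Gleaf}
\|G_{(0,y),s}-V_{\lambda(y)s^{-1-\gamma}}\|_1\le C(s/|y|)^\kappa\qquad\text{for }\rho(y)\le s\le t|y| .
\end{equation}
In particular, as $y\to\pm\infty$, the rescalings $G_{(0,y),\rho(y)}$ subconverge to leaves $V_\mu$ with $\pm\mu\geq\frac12$. So the distance from $(0,y)$ to the free boundary is comparable to $\rho(y)$.

Now let $s_i\to\infty$ be as in the definition of tameness, and pass to a subsequence. If $|y_i|/s_i$ is bounded, the rescalings converge to $\U$. If $|y_i|/s_i\to\infty$, they subconverge to a leaf by \eqref{eq:Gleaf}. So $G$ is tame.

\smallskip
\emph{Step 3: a lower bound for $\Psi=\partial_yG$.} Put $\ell(X)=|x|+\rho(y)$. Fix $\eps>0$ such that $\beta':=\gamma(1+\eps)<\beta$. We claim that
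\begin{equation}\label{eq:lower}
\Psi\ge c\,\ell^{-\beta'}\quad\text{on }\overline{\{G>0\}},\text{ outside a compact set.}
\end{equation}
The function $\Psi$ is a nonnegative Jacobi field of $G$. Differentiating the convergence in Step 1 gives
\begin{equation}\label{eq:Psi}
R^\gamma\Psi(R\,\cdot)\to\Phi\quad\text{locally uniformly in }\Omega .
\end{equation}
With the Harnack inequality, this proves \eqref{eq:lower} where $|x|\ge|y|$. It also shows that $f(y,s)=\Psi(sx_0,y)$ satisfies $f(y,|y|)\ge c|y|^{-\gamma}$ for large $|y|$.

Fix $\vartheta\in(0,\frac12)$ with $c\vartheta^{-\eps}>1$, where $c$ is the constant in Lemma \ref{lem:pos}. There is $K$ such that
\[
f(y,\vartheta s)\ge\vartheta^{-\gamma+\eps}f(y,s)\qquad\text{whenever }0<K\rho(y)\le s\le|y| .
\]
Otherwise take counterexamples with $K\to\infty$. By Step 2, $G_{(0,y),s}\to\U$. The rescalings of $\Psi/f(y,s)$ then subconverge to a positive Jacobi field of $\U$, which violates Lemma \ref{lem:pos}.

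Let $X\in\overline{\{G>0\}}$ be far from the origin, with $|x|<|y|$. Choose $s=\vartheta^j|y|\ge K\rho(y)$ comparable to $\ell(X)$. Iteration gives $f(y,s)\ge cs^{-\gamma}(s/|y|)^\eps$. By Step 2, the rescalings $G_{(0,y),s}$ subconverge to leaves, and the rescaled points $X$ stay in compact subsets of the regular part. The Harnack inequality therefore gives $\Psi(X)\ge cf(y,s)$. Since $|y|\le\ell^{1+\gamma}$, this proves \eqref{eq:lower}.

\smallskip
\emph{Step 4: matching.} Regard $G$ and $\ell$ as functions on $\R^{m+k}$ which depend only on $(x,y_1)$, and write $G^h=G(x,y_1+h)$. Each $G^h$ is tame and satisfies \eqref{eq:rate}, and $u$ satisfies \eqref{eq:rate} too. The leading terms of $u$ and $G$ agree. By Proposition \ref{prop:lead}(2), either $\|u-G\|_R$ is bounded or $R^\gamma(u-G)(R\,\cdot)\to h\Phi$ for some $h$.

In the second case, \eqref{eq:Psi} gives $R^\gamma(u-G^h)(R\,\cdot)\to0$. Applying the proposition again shows that $\|u-G^h\|_R$ is bounded. So after translating $u$ in $y_1$, we have $|u-G|\le Cr^{-\beta}$ in $\R^{m+k}$.

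For large $|y_1|$, this bound and Step 2 show that $u$ and $G$ are close to the same smooth leaf at the scale $\rho(y_1)$. In $B_{c\rho(y_1)}((0,y))$ they are then both positive or both zero, so $u-G$ is harmonic there. The mean value property improves the bound to
\begin{equation}\label{eq:close}
|u-G|\le C\ell^{-\beta}\quad\text{where }\ell\text{ is large.}
\end{equation}

\smallskip
\emph{Step 5: sliding.} We repeat the proof of Lemma \ref{lem:nonlinL} with the family $G^h$. Integrating \eqref{eq:lower} in $y_1$ gives a replacement for \eqref{eq:fol2}. Since $\beta'<\beta$, it follows from \eqref{eq:close} and \eqref{eq:nondeg} that for each $h>0$, where $\ell$ is large,
\begin{equation}\label{eq:strict}
G^h>u\ \text{ on }\{u>0\},\qquad u>G^{-h}\ \text{ on }\{G^{-h}>0\}.
\end{equation}
On each set $\{\ell\le R\}$ the function $u$ is bounded. By Step 2, on this set $G^h\to\infty$ as $h\to\infty$, and $G^{-h}=0$ for large $h$. So $G^{-h}\le u\le G^h$ in $\R^{m+k}$ for large $h$.

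Suppose that $h_*=\inf\{h\geq0:u\le G^h\}$ is positive. After translating in $y_2,\dots,y_k$ and passing to a limit, we get a solution $u_\infty\le G^{h_*}$ with equality at a point of $\overline{\{u_\infty>0\}}$. It satisfies \eqref{eq:close}, and hence \eqref{eq:strict}. By Lemma \ref{lem:touch}, $u_\infty=G^{h_*}$ on a component of $\{G^{h_*}>0\}$. By the maximum principle for $G$ in $\R^{m+1}$, the function $\ell$ is unbounded on that component. This contradicts \eqref{eq:strict}, so $u\le G$. Sliding from below gives $u\ge G$.
\end{proof}

\end{document}
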